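\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\WP}{\mathrm{WP}}

\title[Small eigenvalues and Weil--Petersson distance]{Small eigenvalues and Weil--Petersson distance on families of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
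On any algebraic family of polarized Calabi--Yau $n$-folds, we show that every Laplace eigenvalue of the Ricci-flat metric decays exponentially in the Weil--Petersson distance, at a rate between $2/\sqrt n$ and $2$. Both constants are optimal. This proves the distance conjecture of Ooguri and Vafa for the Laplace spectrum on polarized complex structure moduli. We also find an asymptotic formula for the Weil--Petersson distance over a base of any dimension, which implies Wang's conjectured criterion for finite distance. The main tool is an entropy functional that gives sharp lower bounds for the length of a path of metrics with nonnegative Ricci curvature.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $\pi\colon\mathcal X\to S$ be a smooth projective morphism onto a smooth connected quasi-projective variety, with a relatively ample line bundle $L$. Suppose that the fibers $X_s$ are connected, of dimension $n\ge1$, with trivial canonical bundle. By Yau's theorem, $c_1(L)|_{X_s}$ contains a unique Ricci-flat K\"ahler form $\omega_s$. We write $g_s$ for the metric and
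\[
0<\lambda_1(s)\le\lambda_2(s)\le\cdots
\]
for the nonzero eigenvalues of its Laplacian.

The base carries the Weil--Petersson pseudometric. If $\Omega$ is a local holomorphic family of volume forms on the fibers, with $L^2$-norm $\|\Omega\|$, then on a holomorphic curve with coordinate $\zeta$ it is
\[
-\partial_\zeta\partial_{\bar\zeta}\log\|\Omega\|^2\,|d\zeta|^2 .
\]
Fix $s_0\in S$, and let $d(s)$ be the Weil--Petersson distance from $s_0$ to $s$. This paper compares $\lambda_k(s)$ with $d(s)$, uniformly on $S$.

For induced metrics on one-parameter degenerations, Dai--Yoshikawa \cite{DY} and Cao \cite{Cao} showed that small eigenvalues have order $1/|\log|t||$. As observed in \cite[Section~3.2]{Cao}, diameter bounds give the same order for Ricci-flat metrics. The known picture over a disk is the following.

\begin{theorem}[\cite{RZ,LT,Wan97,BJ}]\label{thm:known}
Consider a polarized Calabi--Yau degeneration over a punctured disk, whose essential skeleton has dimension $m$. If $m=0$, then $\lambda_k(t)\asymp1$ for each $k$, and the puncture is at finite distance. If $m\ge1$, then $\lambda_k(t)\asymp1/|\log|t||$, and every path in the disk tending to the puncture has infinite length.
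\end{theorem}

This does not compute $d(s)$ when $\dim S>1$, since a path may leave the disk to take a shortcut. The Weil--Petersson metric can be very degenerate near the boundary, and it is not clear that a point at infinite distance along every curve is at infinite distance in $S$. Two conjectures address this. Wang \cite{Wan97,Wan03} proposed a Hodge-theoretic criterion for finite distance over any base; see \cite{Lee}. Ooguri and Vafa \cite{OV} conjectured that, far out in a moduli space, an infinite tower of states becomes light at a rate exponential in the distance. The numbers $\sqrt{\lambda_k(s)}$ are the masses of the Kaluza--Klein tower.

To state our results, choose a smooth projective compactification $\bar S$ with simple normal crossing boundary $D$. Near $o\in\bar S$, write $D=\{t_1\cdots t_r=0\}$ and $y_j=-\log|t_j|$. Let $N_j$ be the logarithm of the unipotent part of the monodromy around $t_j=0$, and let $\Omega_o$ span the line $F^n$ of the limit Hodge filtration at $o$. For $J\subset\{1,\dots,r\}$, put
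\[
w(J)=\max\{i\ge0: N_{j_1}\cdots N_{j_i}\Omega_o\ne0\text{ for some }j_1,\dots,j_i\in J\}.
\]
We define the \emph{Hodge scales} $\ell_1\ge\dots\ge\ell_n\ge1$ and the function $\rho$ by
\[
\ell_i=\max\Big(\{1\}\cup\big\{\min_{j\in J}y_j: w(J)\ge i\big\}\Big),
\qquad
\rho=\frac12\Big(\sum_{i=1}^n\log^2\ell_i\Big)^{1/2}.
\]
A finite cover of $\bar S$ by small polydisks defines $\ell_i$ on $S$, up to bounded factors (Lemma~\ref{lem:pullback}). In particular, $\ell_1$ measures logarithmic proximity to the union $D_\infty$ of the components of $D$ with $N_j\Omega_o\neq0$.

Our first result gives the order of the eigenvalues. In all statements, $C$ is independent of $s$ and $k$.

\begin{theorem}\label{thm:eigen}
For all $s\in S$ and $k\ge1$,
\[
\frac{1}{C\,\ell_1(s)}\le\lambda_k(s)\le\frac{Ck^2}{\ell_1(s)} .
\]
\end{theorem}

The second result computes the distance.

\begin{theorem}\label{thm:distance}
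For all $s\in S$,
\[
|d(s)-\rho(s)|\le C(1+\rho(s))^{2/3},
\qquad
d(s)\le\frac{\sqrt n}{2}\log\ell_1(s)+C .
\]
\end{theorem}

Since $\log\ell_1\le2\rho$, we can eliminate the Hodge scales.

\begin{theorem}[Main theorem]\label{thm:main}
For all $s\in S$ and $k\ge1$,
\[
C^{-1}\exp\big(-2d(s)-Cd(s)^{2/3}\big)\le\lambda_k(s)\le Ck^2\exp\Big(-\frac{2}{\sqrt n}\,d(s)\Big).
\]
\end{theorem}

\begin{corollary}[Wang's conjecture]\label{cor:wang}
A point $o\in D$ is at finite Weil--Petersson distance if and only if $N_j\Omega_o=0$ for every component of $D$ through $o$.
\end{corollary}

\begin{remark}
Our lower bound on length applies to every path of polarized Calabi--Yau manifolds from $X_{s_0}$ to $X_s$, whether or not it lies in $S$. So $d(s)$ may be replaced by the distance in the moduli space. Every irreducible component of that space is the image of some $S$ \cite{Vie}, and Theorem~\ref{thm:main} therefore holds on the whole component.
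\end{remark}

\begin{remark}
The rates $2$ and $2/\sqrt n$ are optimal (Corollary~\ref{cor:rates}). For threefolds, in terms of the canonically normalized distance $\phi=\sqrt2\,d$, we obtain $\sqrt{\lambda_k}\le Cke^{-\phi/\sqrt6}$. The constant $1/\sqrt6$ is the one proposed in \cite{ACE,GV}. Earlier evidence for the distance conjecture includes the asymptotic study of wrapped branes in \cite{GPV,GLP} and numerical spectra of quintics \cite{AR}. Ooguri and Wang \cite{OW} obtained analogous bounds on the rate for two-dimensional conformal field theories.
\end{remark}

\begin{remark}
Over a curve, finite distance is related to canonical singularities and to noncollapsing by Wang \cite{Wan03}, Tosatti \cite{Tos} and Takayama \cite{Tak}. Zhang \cite{Zha} showed that noncollapsed limits lie at finite distance in the moduli space. Lee \cite{Lee} proved Wang's criterion outside a set of codimension at least two, with partial results in codimension two. To our knowledge the general case was open.
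\end{remark}

We outline the proofs. Theorem~\ref{thm:eigen} follows the strategy of Li--Tosatti \cite{LT} on a semistable model. The additional input is the several-variable Hodge norm estimate, which identifies the strata carrying the volume. The upper bounds in Theorem~\ref{thm:distance} come from explicit paths.

The main difficulty is the lower bound for $d(s)$. Although it concerns only periods, we prove it with the Ricci-flat metrics. A path in $S$ gives a path of metrics on one manifold, and Weil--Petersson length controls their variation only in $L^2$. We introduce a functional $\cW(g,\tau)$ that measures how much information about a point survives blurring at scale $\sqrt\tau$. When $\Ric\ge0$, its gradient is, at most scales, close in $L^2$ to a tensor with eigenvalues in $[0,\frac12]$. Integrating over scales gives a lower bound for length with the sharp constant (Theorem~\ref{thm:riem}). The functional is modeled on the entropies of Perelman \cite{Per} and Ni \cite{Ni}, with a single density replaced by a decomposition of the volume measure.

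Section~\ref{sec:eigen} proves Theorem~\ref{thm:eigen}. Sections~\ref{sec:lower} and \ref{sec:upper} prove the lower and upper bounds for the distance. Section~\ref{sec:app} contains Corollary~\ref{cor:wang} and further applications.

\subsection*{Notation and conventions}
The Laplacian is $\Delta=d^*d$, and $P_\tau=e^{-\tau\Delta}$. The normalized volume measure of $g_s$ is $\mu_s$; it is proportional to $|\Omega\wedge\bar\Omega|$. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$.

On a closed $q$-manifold with $\Ric\ge0$ and normalized volume $\mu$, we have
\begin{equation}\label{eq:classical}
\frac{\pi^2}{\diam^2}\le\lambda_1\le\lambda_k\le\frac{C_qk^2}{\diam^2},
\qquad
\mu(B(x,a))\le\frac{C_q\,a}{\diam}.
\end{equation}
The eigenvalue bounds are from \cite{ZY,Che}. The last bound is the Bishop--Gromov inequality for an annulus containing $B(x,a)$, centered at a point at distance $\diam/2$ from $x$.

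\section{Small eigenvalues}\label{sec:eigen}

\subsection{Hodge scales}
After taking roots of the $t_j$, we may assume that the local monodromies are unipotent. Deligne's extension of the primitive part of $R^n\pi_*\mathbb C$ is trivialized by single-valued sections $\tilde v$, obtained by untwisting the flat sections $v$. We use two standard facts.

\begin{enumerate}
\item[(H1)] \cite{Sch,CK} The Hodge filtration extends by subbundles. At $o$ it is split by a bigrading $I^{p,q}$, $0\le p,q\le n$, for which each $N_j$ has bidegree $(-1,-1)$ and the polarization pairs $I^{p,q}$ with $I^{n-p,n-q}$. All operators $\sum_{j\in J}c_jN_j$ with $c_j>0$ have the same monodromy weight filtration $W^J$, which we center at $0$.
\item[(H2)] \cite[Theorem~5.21]{CKS}, \cite[Section~3.4]{Kas} Every $\|\tilde v\|$ is bounded by a power of $\max y_j$. Suppose $v\in\bigcap_jW^{\{1,\dots,j\}}_{l_j}$, and $v$ is not in the sum of these intersections over the smaller multi-indices. Then, with $y_{r+1}=1$,
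\[
\|\tilde v\|^2\asymp\prod_j(y_j/y_{j+1})^{l_j}\qquad\text{for } y_1\ge\dots\ge y_r\ge1 .
\]
\end{enumerate}

Let $\Omega$ generate the extension of $F^n$, with value $\Omega_o$ at $o$. On the sector $y_1\ge\dots\ge y_r\ge1$, set
\[
m_j=w(\{1,\dots,j\})-w(\{1,\dots,j-1\})\ge0 .
\]
The list $\ell_1,\dots,\ell_n$ then consists of each $y_j$ repeated $m_j$ times, followed by $1$'s.

\begin{lemma}\label{lem:hodge}
\begin{enumerate}
\item For any $N=\sum_{j\in J}c_jN_j$ with $c_j>0$, the largest $i$ with $N^i\Omega_o\ne0$ is $w(J)$. Moreover $w(J)\le n$.
\item The number $w(J)$ is locally constant as $o$ moves in $\bigcap_{j\in J}\{t_j=0\}$.
\item Let $a_1\ge\dots\ge a_r>0$. Along the path $y_j=y^{a_j}$, $y\to\infty$, with the other coordinates zero, $\|\Omega\|^2\asymp\prod y_j^{m_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $F^n$ is a line, $\Omega_o$ spans one of the spaces $I^{n,q}$. Choose a Jordan basis for $N$ consisting of bihomogeneous vectors. Up to a scalar, $\Omega_o$ belongs to this basis, and it starts its chain because $F^{n+1}=0$. Hence the largest $i$ with $N^i\Omega_o\ne0$ is the exact weight of $\Omega_o$ in $W^J$. It is thus independent of the $c_j$, and for generic $c_j$ it equals $w(J)$. The bound $w(J)\le n$ follows from the bidegrees.

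(2) The isomorphism $N^l\colon \mathrm{Gr}^{W^J}_l\to\mathrm{Gr}^{W^J}_{-l}$ and the polarization show that the numbers $\dim\mathrm{Gr}_F^p\mathrm{Gr}_l^{W^J}$ are symmetric about $p=(n+l)/2$. Therefore $\sum_{p\ge1}\dim(F^p\cap W_l^J)$ does not depend on $o$. Each summand is upper semicontinuous, so each is locally constant. Now take $p=n$ and use (1).

(3) The filtrations $W^J$ are bigraded and $\Omega_o$ spans $I^{n,q}$. So (H2) applies to $v=\Omega_o$, with $l_j=w(\{1,\dots,j\})$. The coefficients of $\Omega-\tilde\Omega_o$ vanish at $o$, so its norm tends to zero along the path.
\end{proof}

\begin{lemma}\label{lem:pullback}
Let $\varphi\colon B\to\bar S$ be holomorphic, where $B$ is smooth and $\varphi^{-1}(D)$ lies in a simple normal crossing divisor $D_B$. The Hodge scales of the pulled-back family satisfy $\ell_i'\asymp\ell_i\circ\varphi$, locally on $B$.
\end{lemma}

\begin{proof}
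Fix $o'\in B$. By Lemma~\ref{lem:hodge}(2), we may center the chart of $\bar S$ at $\varphi(o')$. Write $t_j\circ\varphi=\text{unit}\cdot\prod_l (t'_l)^{b_{jl}}$. Then
\[
y_j\asymp\max\{y_l':b_{jl}>0\},\qquad N_l'=\sum_jb_{jl}N_j,
\]
and the limit filtrations differ by an operator $\exp(\sum c_jN_j)$. By Lemma~\ref{lem:hodge}(1), $w'(J')=w(J)$, where $J$ is the set of $j$ with $b_{jl}>0$ for some $l\in J'$. This gives $\ell_i'\lesssim\ell_i$. Conversely, given $J$, form $J'$ by choosing for each $j\in J$ an index $l$ attaining the maximum above. Then $w'(J')\ge w(J)$, which gives $\ell_i\lesssim\ell_i'$.
\end{proof}

\subsection{Volume estimates on a semistable model}\label{sec:model}
We use the semistable reduction theorem of Adiprasito--Liu--Temkin \cite{ALT}, which completes the work of Abramovich--Karu \cite{AK}. It provides a generically finite surjection $\varphi\colon B\to\bar S$, a simple normal crossing divisor $D_B\supset\varphi^{-1}(D)$, and a morphism $f\colon\cY\to B$ of smooth projective varieties, with the following properties. Over $B\setminus D_B$, $f$ is the pulled-back family. The divisor $f^{-1}(D_B)$ has simple normal crossings. In suitable local coordinates,
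\begin{equation}\label{eq:semistable}
t_j=z_{j,0}z_{j,1}\cdots z_{j,n_j}\qquad(1\le j\le r),
\end{equation}
and the other coordinates of $\cY$ are the other coordinates of $B$ together with fiber coordinates $z'$.

The functions $\lambda_k$ and $d$ are continuous on $S$, and $\varphi(B\setminus D_B)$ is dense. By Lemma~\ref{lem:pullback} and compactness, it suffices to prove Theorems~\ref{thm:eigen} and \ref{thm:distance} near one point $o\in D_B$, on one sector $y_1\ge\dots\ge y_r$. We work there from now on, shrink the neighborhood freely, and write $s$ also for a point of $B$.

The monodromies are now unipotent, and the extension of $F^n$ is $f_*K_{\cY/B}$ \cite{Kol}. So $\Omega$ is a section of $K_{\cY/B}$ that vanishes only along $f^{-1}(D_B)$.

For a component $E$ of $f^{-1}\{t_j=0\}$, put $y_E=y_j$ and $x_E=-\log|\sigma_E|$. Here $\sigma_E$ is the canonical section of $\mathcal O(E)$, measured in a smooth metric with $|\sigma_E|\le1$. Fix a K\"ahler form $\omega_\cY$ on $\cY$. On the smooth fibers,
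\begin{equation}\label{eq:xE}
0\le x_E\le Cy_E,\qquad -C\omega_\cY\le i\partial\bar\partial x_E\le C\omega_\cY .
\end{equation}

\begin{proposition}\label{prop:volume}
On the sector, the following hold.
\begin{enumerate}
\item There is a chart \eqref{eq:semistable}, centered over $o$, in which $n_j=m_j$ for all $j$ and $\Omega$ generates $K_{\cY/B}$.
\item $\|\Omega\|^2\asymp\prod_jy_j^{m_j}$.
\item For all $\tau\ge1$ and all real numbers $c_E$,
\[
\mu_s\big\{|x_E-c_E|\le\sqrt{\tau y_E}\text{ for all }E\big\}\lesssim\prod_{i=1}^n\min(1,\tau/\ell_i)^{1/2}.
\]
\item $\int_{X_s}|dx_E|^2\,d\mu_s\lesssim y_E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cover $f^{-1}(o)$ by finitely many small charts \eqref{eq:semistable} centered on it. In one chart, let $a_{j,i}\ge0$ be the vanishing order of $\Omega$ along $z_{j,i}=0$, and put $x_{j,i}=-\log|z_{j,i}|$. The measure $|\Omega\wedge\bar\Omega|$ on a fiber is comparable to the product of Lebesgue measure in the angles and in $z'$ with the measures
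\[
\exp\Big(-2\sum_ia_{j,i}x_{j,i}\Big)dx\quad\text{on the simplices}\quad\Big\{x_{j,i}\ge0,\ \sum_ix_{j,i}=y_j\Big\}.
\]
Call $z_{j,i}$ essential if $a_{j,i}=0$. Let $e_j+1$ be the number of essential coordinates in the $j$-th group, and put $e_j=0$ if there are none. A box of side $\delta\ge1$ has mass $\lesssim\min(\delta,y_j)^{e_j}$ in the $j$-th simplex. If the group has no essential coordinate, the whole simplex has mass $\lesssim e^{-y_j}$.

We claim that
\begin{equation}\label{eq:polymatroid}
\sum_{j\in J}e_j\le w(J)\qquad\text{for every }J .
\end{equation}
Since $w$ is monotone, we may assume that each group in $J$ has an essential coordinate. Take a point of the chart where exactly the essential coordinates of these groups vanish. Approach its image along $y_j=y$ for $j\in J$, keeping the other coordinates fixed. The chart contributes $\gtrsim y^{\sum_Je_j}$ to $\|\Omega\|^2$. By Lemma~\ref{lem:hodge}(2) and (3), $\|\Omega\|^2\asymp y^{w(J)}$. This proves the claim.

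By summation by parts, \eqref{eq:polymatroid} implies
\begin{equation}\label{eq:abel}
\prod_j\delta_j^{e_j}\le\prod_j\delta_j^{m_j}\qquad\text{whenever }\delta_1\ge\dots\ge\delta_r\ge1 .
\end{equation}

Now use a path from Lemma~\ref{lem:hodge}(3) with $a_1>\dots>a_r>0$. A chart in which some group has no essential coordinate contributes $o(1)$. Hence one of the other charts has $\sum e_ja_j\ge\sum m_ja_j$. By \eqref{eq:polymatroid} and summation by parts, this forces $e_j=m_j$ for all $j$. Recentering at a point where exactly the essential coordinates vanish gives (1).

The chart in (1) gives the lower bound in (2), and \eqref{eq:abel} with $\delta_j=y_j$ gives the upper bound. Each $x_{j,i}$ differs from some $x_E$ by a bounded function. So (3) follows from (2) and \eqref{eq:abel}, with $\delta_j=\min(\sqrt{\tau y_j},y_j)$. Finally, by \eqref{eq:xE},
\[
\int i\partial x_E\wedge\bar\partial x_E\wedge\omega_s^{n-1}
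=-\int x_E\,i\partial\bar\partial x_E\wedge\omega_s^{n-1}
\le Cy_E\int\omega_\cY\wedge\omega_s^{n-1}.
\]
The last integral is independent of $s$, which proves (4).
\end{proof}

\subsection{Proof of Theorem \ref{thm:eigen}}
By \eqref{eq:classical}, it suffices to show that $\lambda_1\lesssim1/\ell_1$ and $\diam^2\lesssim\ell_1$.

The volume of $g_s$ is constant, so the diameter is bounded below and $\lambda_1\lesssim1$. For the first inequality we may therefore assume that $\ell_1$ is large. Apply Proposition~\ref{prop:volume}(3) with $c_E=\int x_E\,d\mu_s$ and $\tau=c\ell_1$. For a small fixed $c>0$, the set in question has measure at most $1/2$. Thus some $x_E$ has variance $\gtrsim\ell_1y_E$. By Proposition~\ref{prop:volume}(4), its Rayleigh quotient is $\lesssim1/\ell_1$.

For the second inequality we argue as in \cite{LT}. In the chart of Proposition~\ref{prop:volume}(1), let $U\subset X_s$ be the set where $x_{j,i}\ge y_j/(2m_j+2)$ for all $j,i$, and $z'$ lies in a fixed small polydisk. Then $\mu_s(U)\gtrsim1$. Equip $U$ with the flat metric
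\[
\omega'=\sum_{j,l}\frac{i\,d\log z_{j,l}\wedge d\log\bar z_{j,l}}{y_j}+\sum_l i\,dz'_l\wedge d\bar z'_l .
\]
Its volume is $\asymp1$, and its volume measure is comparable to $\mu_s$. After cutting the angular circles, $U$ is a convex Euclidean set of diameter $\lesssim\sqrt{\ell_1}$.

By \eqref{eq:xE}, for a large fixed $C$ the form
\[
\hat\omega=C\omega_\cY+i\partial\bar\partial\sum_Ex_E^2/y_E
\]
is K\"ahler on $X_s$, and $\hat\omega\gtrsim\omega'$ on $U$. Therefore
\[
\int_U\omega_s\wedge(\omega')^{n-1}\lesssim\int_{X_s}\omega_s\wedge\hat\omega^{n-1}\lesssim1 .
\]
So $\tr_{\omega'}\omega_s$ has bounded mean on $U$. Averaging the $g_s$-lengths of straight segments shows that the mean $g_s$-distance between two points of $U$ is $\lesssim\sqrt{\ell_1}$. Hence some ball of radius $C\sqrt{\ell_1}$ has measure $\gtrsim1$. By \eqref{eq:classical}, $\diam\lesssim\sqrt{\ell_1}$. \qed

\section{Lower bound}\label{sec:lower}
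We first prove a length estimate for metrics with nonnegative Ricci curvature, and then apply it to the Calabi--Yau family.

\subsection{An entropy functional}
Let $M$ be a closed connected manifold of dimension $q$ with a fixed volume form, and let $\mu$ be the associated probability measure. We call a metric \emph{admissible} if it has this volume form and $\Ric\ge0$. In this subsection and the next, constants depend only on $q$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu)$.

\begin{definition}
A \emph{kernel} consists of a probability space $(A,\nu)$ and a measurable function $p\colon A\times M\to(0,\infty)$, with $\log p(a,\cdot)$ bounded in $C^\infty(M)$ uniformly in $a$, such that
\[
\int_Ap(a,x)\,d\nu(a)=1,\qquad\int_Mp(a,x)\,d\mu(x)=1 .
\]
With derivatives taken on $M$, its information, Fisher tensor and Fisher information are
\[
I(p)=\iint p\log p,\qquad T(p)=\int_A\frac{dp\otimes dp}{p}\,d\nu,\qquad F_g(p)=\int_M\tr_gT(p)\,d\mu .
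\]
For $\tau,R>0$, set
\[
\cW(g,\tau)=\sup_p\big(I(p)-\tau F_g(p)\big),\qquad
\cE_R(g)=2\int_0^R\cW(g,e^{2\sigma})\,d\sigma .
\]
\end{definition}

The constant kernel shows that $\cW\ge0$. The model case is a flat torus with sides $e^{\sigma_i}$, where $\cW(g,e^{2\sigma})=\sum(\sigma_i-\sigma)_++O(1)$ and $\cE_R$ is close to $\sum(\sigma_i)_+^2$ for large $R$.

\begin{theorem}\label{thm:riem}
Let $g_u$, $0\le u\le1$, be a piecewise smooth path of admissible metrics. Let $h_+$ be the positive part of $h=\partial_ug_u$, and put $\Lambda=\frac12\int_0^1\|h_+\|\,du$. For $R\ge2$, put
\[
b=C\sqrt{R\log R},\qquad G(x)=x-b\log(1+x/b),
\]
where $C$ is a sufficiently large dimensional constant. Then
\[
G\big(\sqrt{\cE_R(g_1)}\big)\le\sqrt{\cE_R(g_0)}+\Lambda .
\]
\end{theorem}

Fix an admissible metric $g$. Its heat kernel $K_\tau$, taken with respect to $\mu$, is a kernel with $(A,\nu)=(M,\mu)$. Put
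\[
\cH(\tau)=I(K_\tau),\qquad\Pi_\tau=2\tau\,T(K_\tau),\qquad\kappa(\tau)=\int\tr\Pi_\tau\,d\mu .
\]
For any kernel $p$, let $Q(p)=\iint p\,|\nabla^2\log p|^2$. The heat flow on $M$ preserves kernels. Integration by parts and Bochner's formula give
\begin{equation}\label{eq:flow}
\frac{d}{d\eta}I(P_\eta p)=-F_g(P_\eta p),\qquad
\frac{d}{d\eta}F_g(P_\eta p)\le-2Q(P_\eta p).
\end{equation}
In particular, $2\tau\cH'(\tau)=-\kappa(\tau)$.

The first assertion below is a standard consequence of the reverse Poincar\'e inequality; compare \cite{Bam} for Ricci flows.

\begin{lemma}\label{lem:heat}
\begin{enumerate}
\item $0\le\Pi_\tau\le g$.
\item For every smooth $\phi$, $\int(g-\Pi_\tau)(\nabla\phi,\nabla\phi)\,d\mu\le6\tau\|\Delta\phi\|^2$.
\item For $0<\epsilon\le1$, \ $0\le\cH(\epsilon\tau)-\cW(g,\tau)\le\frac q2(1+\log\epsilon^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Ric\ge0$, we have the local Poincar\'e inequalities \cite[Theorem~4.7.2]{BGL}:
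\begin{equation}\label{eq:BL}
2\tau|\nabla P_\tau\phi|^2\le P_\tau(\phi^2)-(P_\tau\phi)^2\le2\tau P_\tau|\nabla\phi|^2 .
\end{equation}

(1) For a unit vector $v$ at $x$, take $\phi=\partial_v\log K_\tau(\cdot,x)$. At $x$, we have $P_\tau\phi=0$, while $P_\tau(\phi^2)$ and $\partial_vP_\tau\phi$ both equal $T(K_\tau)(v,v)$. The left inequality in \eqref{eq:BL} gives the claim.

(2) Let $v=\nabla P_\tau\phi$. At each point $x$,
\[
|v|^2=\int\big(\phi-P_\tau\phi(x)\big)\,\partial_vK_\tau(\cdot,x)\,d\mu .
\]
By Cauchy--Schwarz and \eqref{eq:BL}, $|v|^4\le\Pi_\tau(v,v)\,P_\tau|\nabla\phi|^2$. Hence $2|v|^2\le\Pi_\tau(v,v)+P_\tau|\nabla\phi|^2$, and
\[
\int(g-\Pi_\tau)(v,v)\,d\mu\le\|\nabla\phi\|^2-\|\nabla P_\tau\phi\|^2\le2\tau\|\Delta\phi\|^2 .
\]
The spectral theorem also gives $\|\nabla\phi-v\|^2\le\tau\|\Delta\phi\|^2$. Since $0\le g-\Pi_\tau\le g$, these two bounds imply (2).

(3) By (1), $\kappa\le q$, so it suffices to treat $\epsilon=1$. Testing with $K_\tau$ gives $\cW\ge\cH(\tau)-q/2$. For any kernel $p$, \eqref{eq:flow} gives $I(p)-\tau F_g(p)\le I(P_\tau p)$. Jensen's inequality for the probability measures $p(a,\cdot)\mu$ gives $I(P_\tau p)\le\cH(\tau)$.
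\end{proof}

\subsection{Variation of the functional}
The next lemma compares the gradient of $\cW$ with $\Pi$.

\begin{lemma}\label{lem:gradient}
For every admissible $g$ and $\tau>0$, there is a symmetric $2$-tensor $\Sigma\in L^2$ with the following properties.
\begin{enumerate}
\item For all admissible $g'$ and all $\tau'>0$,
\[
\cW(g',\tau')\ge\cW(g,\tau)+\frac12\int\tr_g\Sigma\,d\mu-\frac{\tau'}{2\tau}\int\tr_{g'}\Sigma\,d\mu .
\]
\item For $0<\epsilon\le1$,
\[
\|\Sigma-\Pi_{\epsilon\tau}\|^2\le\kappa(\epsilon\tau)-\int\tr_g\Sigma\,d\mu+C\epsilon .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Phi=I-\tau F_g$. Given $\delta>0$, choose a kernel $p'$ with $\Phi(p')\ge\cW-\delta$. The function $\Phi(P_\eta p')-\delta\eta$ attains its maximum at some $\eta\ge0$; let $p=P_\eta p'$. Then $\Phi(p)\ge\cW-\delta$. The right derivative at the maximum is nonpositive, so \eqref{eq:flow} gives
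\[
2\tau Q(p)\le F_g(p)+\delta .
\]

Put $\Sigma_\delta=2\tau T(p)$ and $\kappa_\delta=\int\tr\Sigma_\delta\,d\mu$. Differentiating $\int_Ap\,d\nu=1$ twice gives $\int_Ap\,\nabla^2\log p\,d\nu=-T(p)$. By Jensen's inequality,
\begin{equation}\label{eq:Sigma}
\|\Sigma_\delta\|^2\le4\tau^2Q(p)\le\kappa_\delta+2\tau\delta .
\end{equation}
Since $\kappa_\delta\le\sqrt q\,\|\Sigma_\delta\|$, all three quantities are at most $C$ for small $\delta$.

For fixed $a$, let $\psi=\log p(a,\cdot)$. Integration by parts gives
\[
\int p|\nabla\psi|^4\,d\mu=\int p\big(|\nabla\psi|^2\Delta\psi-2\nabla^2\psi(\nabla\psi,\nabla\psi)\big)\,d\mu ,
\]
so $\int p|\nabla\psi|^4\le C\int p|\nabla^2\psi|^2$. As $\Delta\sqrt p=\sqrt p\,(\frac12\Delta\psi-\frac14|\nabla\psi|^2)$, we obtain
\[
\int_A\|\Delta\sqrt p\|^2\,d\nu\le CQ(p)\le C\tau^{-2}.
\]
Now $\Sigma_\delta=8\tau\int_Ad\sqrt p\otimes d\sqrt p\,d\nu$. Applying Lemma~\ref{lem:heat}(2) at time $\epsilon\tau$ to each $\sqrt{p(a,\cdot)}$ yields
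\[
\langle\Sigma_\delta,\Pi_{\epsilon\tau}\rangle\ge\kappa_\delta-C\epsilon .
\]
Also $\|\Pi_{\epsilon\tau}\|^2\le\kappa(\epsilon\tau)$ by Lemma~\ref{lem:heat}(1). Together with \eqref{eq:Sigma}, these give
\[
\|\Sigma_\delta-\Pi_{\epsilon\tau}\|^2\le\kappa(\epsilon\tau)-\kappa_\delta+C\epsilon+2\tau\delta .
\]
Let $\Sigma$ be a weak limit of $\Sigma_\delta$ as $\delta\to0$. Then (2) holds. Using $p$ as a competitor for $\cW(g',\tau')$ and passing to the limit gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riem}]
Write $\cW(u,\sigma)=\cW(g_u,e^{2\sigma})$. This function is locally Lipschitz. Indeed, $\cW(g,\tau)$ is finite and convex in $\tau$, and $e^{-c}g\le g'\le e^cg$ implies
\[
\cW(g,e^c\tau)\le\cW(g',\tau)\le\cW(g,e^{-c}\tau).
\]
At a point of differentiability, Lemma~\ref{lem:gradient}(1) gives $\partial_u\cW=\frac12\langle h,\Sigma\rangle$ and $\partial_\sigma\cW=-\int\tr\Sigma\,d\mu$.

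Take $\epsilon=1/R$, and let $\Pi^\sigma$, $\kappa^\sigma$, $\cH^\sigma$ be the heat kernel quantities of $g_u$ at time $\epsilon e^{2\sigma}$. Thus $\partial_\sigma\cH^\sigma=-\kappa^\sigma$. By Lemma~\ref{lem:gradient}(2), almost everywhere,
\[
2\partial_u\cW\le\langle h,\Pi^\sigma\rangle+\|h\|\big(\partial_\sigma(\cW-\cH^\sigma)+C/R\big)^{1/2}.
\]
By Lemma~\ref{lem:heat}(3), the expression in parentheses has integral at most $C\log R$ over $0\le\sigma\le R$. Put $Z=\int_0^R\Pi^\sigma d\sigma$. Cauchy--Schwarz in $\sigma$ gives, for almost every $u$,
\[
\frac{d}{du}\cE_R(g_u)\le\langle h,Z\rangle+C\|h\|\sqrt{R\log R}.
\]

Since $0\le\Pi\le g$, we have $\langle\Pi^{\sigma'},\Pi^\sigma\rangle\le\kappa^\sigma$. We use this for $\sigma'\le\sigma$, integrate by parts, and apply Lemma~\ref{lem:heat}(3) again:
\[
\|Z\|^2\le2\int_0^R\sigma\kappa^\sigma d\sigma\le2\int_0^R\cH^\sigma d\sigma\le\cE_R(g_u)+CR\log R .
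\]
As $Z\ge0$, we have $\langle h,Z\rangle\le\|h_+\|\|Z\|$. As the volume form is fixed, $\tr h=0$, so $\|h\|\le\sqrt q\,\|h_+\|$. Altogether,
\[
\frac{d}{du}\cE_R\le\|h_+\|\big(\sqrt{\cE_R}+b\big).
\]
This says that $\frac{d}{du}G(\sqrt{\cE_R})\le\frac12\|h_+\|$. Integrate, and use $G(x)\le x$.
\end{proof}

\subsection{Proof of the lower bound for the distance}\label{sec:lowerproof}
Consider a path of polarized Calabi--Yau manifolds from $X_{s_0}$ to $X_s$. We recall the metric description of its length \cite{Schu,Tia,Tod}. The Ricci-flat forms extend to a closed $(1,1)$-form on the total space. The horizontal lift defined by this form preserves the fiberwise symplectic forms. Its Kodaira--Spencer form $\alpha$ is harmonic and symmetric, and the Weil--Petersson speed is $\|\alpha\|_{L^2(\mu)}$.

The lift thus gives a path of admissible metrics on $X_{s_0}$. If $\alpha$ has singular values $\alpha_1,\dots,\alpha_n$ at a point, then $h$ has eigenvalues $\pm2\alpha_i$ there. Hence $\frac12\|h_+\|=\|\alpha\|$, and $\Lambda$ in Theorem~\ref{thm:riem} is exactly the Weil--Petersson length.

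It remains to estimate the functional at the endpoints. Put $\sigma_i=\frac12\log\ell_i(s)$, so that $\rho^2=\sum\sigma_i^2$.

\begin{lemma}\label{lem:test}
For $\sigma\ge0$, we have $\cW(g_s,e^{2\sigma})\ge\sum_i(\sigma_i-\sigma)_+-C$.
\end{lemma}

\begin{proof}
Let $\tau=e^{2\sigma}$, and consider the map $\Xi=(x_E/\sqrt{\tau y_E})_E$ from $X_s$ to a Euclidean space $A$. Set
\[
\gamma(a)=\prod_E\frac1{\pi(1+a_E^2)},\qquad\bar\gamma(a)=\int\gamma(a-\Xi)\,d\mu_s .
\]
Then $p(a,x)=\gamma(a-\Xi(x))/\bar\gamma(a)$ is a kernel for $d\nu=\bar\gamma\,da$. Its Fisher tensor is $\frac12\sum_Ed\Xi_E\otimes d\Xi_E$. So $\tau F_{g_s}(p)\le C$ by Proposition~\ref{prop:volume}(4). Its information is
\[
I(p)=\int\gamma\log\gamma-\int\bar\gamma\log\bar\gamma\ge-\log\sup\bar\gamma-C .
\]
The suprema of $\gamma$ over the cubes of a unit grid have bounded sum. Hence Proposition~\ref{prop:volume}(3) gives $\sup\bar\gamma\lesssim\prod_i\min(1,\tau/\ell_i)^{1/2}$, and the lemma follows.
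\end{proof}

Take $R=\max(2,\sigma_1)$, so that $R\asymp1+\rho$. By Lemma~\ref{lem:test},
\begin{equation}\label{eq:Elower}
\cE_R(g_s)\ge\rho^2-CR,\qquad\text{hence}\qquad\sqrt{\cE_R(g_s)}\ge\rho-C .
\end{equation}
For the fixed metric $g_{s_0}$, $\cH(\tau)$ decays exponentially, so $\cE_R(g_{s_0})$ is bounded independently of $R$. Since $G$ is increasing, Theorem~\ref{thm:riem} gives
\[
\Lambda\ge\rho-C\sqrt R\,(\log R)^{3/2}\ge\rho-C(1+\rho)^{2/3}.
\]
The path was arbitrary, so this proves the lower bound in Theorem~\ref{thm:distance}. \qed

\section{Upper bound}\label{sec:upper}

\subsection{A sharp Schwarz lemma}
Estimates of the following kind are classical \cite{Sch,Sim}. We include a proof because we need the exact constant.

\begin{lemma}\label{lem:schwarz}
Under any holomorphic map from the upper half-plane to $S$, the Weil--Petersson metric pulls back to at most $n|d\zeta|^2/(2\operatorname{Im}\zeta)^2$.
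\end{lemma}

\begin{proof}
We work on the unit disk, where the comparison metric has density $\chi=(1-|\zeta|^2)^{-2}$ and $\partial\bar\partial\log\chi=2\chi$. By dilation, we may assume that the map extends past the boundary.

Let $H^p=F^p/F^{p+1}$, and let $\theta\colon H^p\to H^{p-1}$ be the Higgs field evaluated on $\partial_\zeta$. Let $u_p$ be the square of its operator norm, with $u_0=u_{n+1}=0$. Then $u_n$ is the Weil--Petersson density. For a holomorphic section $e$ of $H^p$, Griffiths' curvature formula gives
\[
\partial\bar\partial\log|e|^2\ge\frac{|\theta^*e|^2-|\theta e|^2}{|e|^2},
\]
with equality where the Chern derivative of $e$ vanishes.

Put $c_p=p(n+1-p)$. Let $\beta$ be the maximum of $u_p/(c_p\chi)$ over the disk and over $1\le p\le n$. Suppose $\beta>0$, and consider a point and an index attaining it. Choose $e$ to realize the norm of $\theta$ there, with vanishing Chern derivative. Then $\log(|\theta e|^2/(|e|^2\chi))$ has a local maximum. At that point,
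\[
2\chi\ge2u_p-u_{p-1}-u_{p+1}\ge\beta\chi(2c_p-c_{p-1}-c_{p+1})=2\beta\chi .
\]
So $\beta\le1$, and $u_n\le n\chi$.
\end{proof}

\subsection{Proof of the upper bounds for the distance}
We work in the chart of Section~\ref{sec:model}, with $t_j=e^{i\zeta_j}$ and $\zeta_j=\xi_j+iy_j$. The other coordinates stay fixed along all our paths. After rescaling, we may assume that the family is defined for $y_j>0$, and that Proposition~\ref{prop:volume}(2) holds for $y_1\ge\dots\ge y_r\ge1$. The points with $1\le y_j\le2$ for all $j$ lie in a compact subset of $B\setminus D_B$, so they are at bounded distance from $s_0$.

\medskip\noindent\emph{Step 1: reduction to $y_1=\ell_1$.}
If $y_j>\ell_1$, then $w(\{j\})=0$. By Lemma~\ref{lem:hodge}(2), $N_j\Omega$ vanishes along $t_j=0$. So the Gauss--Manin derivative $\nabla_{\partial_{\zeta_j}}\Omega$ is $t_j$ times a section of Deligne's extension. By (H2) and $\|\Omega\|\gtrsim1$,
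\[
|\partial_{\zeta_j}|_{\WP}\le\frac{\|\nabla_{\partial_{\zeta_j}}\Omega\|}{\|\Omega\|}\lesssim e^{-y_j}(\max_ly_l)^C .
\]
Follow the path $y_j(u)=\min(y_j,u)$ as $u$ decreases from $y_1$ to $\ell_1$. Its speed is $\lesssim e^{-u}u^C$, so its length is bounded. It stays in the sector and does not change the Hodge scales.

\medskip\noindent\emph{Step 2: the bound by $\ell_1$.}
Consider the map from the upper half-plane given by
\[
\zeta_j=\xi_j+i+\zeta\,(y_j-1)/\ell_1 .
\]
It sends $i\ell_1$ to our point, and $i$ into the compact set above. By Lemma~\ref{lem:schwarz}, the image of the vertical segment between them has length at most $\frac{\sqrt n}2\log\ell_1$. This proves the second inequality of Theorem~\ref{thm:distance}.

\medskip\noindent\emph{Step 3: the bound by $\rho$.}
By Step 2, we may assume $\rho\ge1$. Put $b_j=\log y_j$; by Step 1, $0\le b_j\le2\rho$. Let $\Psi$ be the average of $\log\|\Omega\|^2$ over the angles $\xi$, as a function of $\beta_j=\log\operatorname{Im}\zeta_j$. By Proposition~\ref{prop:volume}(2),
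\begin{equation}\label{eq:Psi}
\Psi(\beta)=\sum_jm_j\beta_j+O(1)\qquad\text{on the cone }\beta_1\ge\dots\ge\beta_r\ge0 .
\end{equation}

Consider the paths $\beta(u)=ub+c$, $0\le u\le1$, with constant angles, where $c$ lies in this cone. Averaged over the angles, their squared speed is
\[
\frac14\Big(\sum_jb_j^2\,\partial_j\Psi-\sum_{j,l}b_jb_l\,\partial_j\partial_l\Psi\Big)(ub+c).
\]
Fix a smooth probability density compactly supported in the open cone, dilate it by $\sqrt\rho$, and average over $c$ with respect to it. Integrating by parts in $c$ and using \eqref{eq:Psi}, the mean squared speed is
\[
\frac14\sum_jm_jb_j^2+O(\rho^{3/2})=\rho^2+O(\rho^{3/2}).
\]
So one of these paths has length at most $\rho+C\sqrt\rho$, with $|c|\lesssim\sqrt\rho$. By Lemma~\ref{lem:schwarz}, applied in one coordinate at a time, its endpoints are within $C\sqrt\rho$ of the compact set and of our point. Hence
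\begin{equation}\label{eq:upper}
d(s)\le\rho+C\sqrt{1+\rho}.
\end{equation}
This completes the proofs of Theorems~\ref{thm:distance} and \ref{thm:main}. \qed

\section{Applications and Discussions}\label{sec:app}

\subsection{Points at finite distance}
\begin{proof}[Proof of Corollary \ref{cor:wang}]
If $N_j\Omega_o\ne0$ for some $j$, then $\ell_1\ge y_j\to\infty$ as $s\to o$. By Theorem~\ref{thm:distance}, $d(s)\to\infty$, so every path tending to $o$ has infinite length. Otherwise $(\sum_jN_j)\Omega_o=0$. Then $o$ is at finite distance along the diagonal disk, by Wang's one-parameter criterion \cite{Wan97}.
\end{proof}

Theorems~\ref{thm:eigen} and \ref{thm:distance}, together with \eqref{eq:classical}, also give the following.

\begin{corollary}
For a sequence $s_i\in S$, the following are equivalent:
\begin{enumerate}
\item $d(s_i)$ is bounded;
\item $\lambda_1(s_i)$ is bounded away from zero;
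\item $\diam(X_{s_i},g_{s_i})$ is bounded;
\item $s_i$ has no accumulation point on $D_\infty$.
\end{enumerate}
\end{corollary}

By Donaldson--Sun \cite{DS}, every Weil--Petersson bounded sequence therefore has a subsequence converging in the Gromov--Hausdorff sense to a normal projective variety with log terminal singularities.

\subsection{Decay rates along curves}
\begin{corollary}\label{cor:rates}
Consider a holomorphic disk in $\bar S$ that meets $D$ only at $t=0$, and suppose that its essential skeleton has dimension $m\ge1$. Then, with the distance measured in all of $S$, and for each fixed $k$,
\[
d(t)\sim\frac{\sqrt m}2\log|\log|t||,\qquad
\lim_{t\to0}\frac{-\log\lambda_k(t)}{d(t)}=\frac2{\sqrt m}.
\]
\end{corollary}

\begin{proof}
After a base change, $\|\Omega\|^2\asymp|\log|t||^m$ by \cite{BJ}. By Lemmas~\ref{lem:hodge}(3) and \ref{lem:pullback}, the first $m$ Hodge scales are comparable to $|\log|t||$, and the others are bounded. Now apply Theorems~\ref{thm:eigen} and \ref{thm:distance}.
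\end{proof}

Every $m\in\{1,\dots,n\}$ occurs, for example for products of elliptic curves. Taking $m=1$ and $m=n$ shows that neither rate in Theorem~\ref{thm:main} can be improved in general.

\subsection{The distance from the heat kernel}
To leading order, the distance is determined by the Riemannian manifold $(X_s,g_s)$ alone.

\begin{corollary}
Let $K_\tau$ be the heat kernel of $g_s$ with respect to $\mu_s$. As $d(s)\to\infty$,
\[
d(s)^2\sim\int_1^\infty\Big(\iint K_\tau\log K_\tau\,d\mu_s\,d\mu_s\Big)\frac{d\tau}{\tau}.
\]
\end{corollary}

\begin{proof}
Take $R$ as in Section~\ref{sec:lowerproof}. By \eqref{eq:Elower}, \eqref{eq:upper} and Theorem~\ref{thm:riem}, $\cE_R(g_s)\sim\rho^2\sim d(s)^2$. By Lemma~\ref{lem:heat}(3), the integral over $1\le\tau\le e^{2R}$ is $\cE_R(g_s)+O(R)$. For larger $\tau$, use Jensen's inequality $\cH(\tau)\le\log\sum_{k\ge0}e^{-2\tau\lambda_k}$ and the bound $\lambda_k\gtrsim k^{1/n}/\diam^2$ from \cite{LY}. Since $\diam^2\lesssim e^{2R}$, the remaining integral is bounded.
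\end{proof}

\subsection{Other Ricci-flat manifolds}
Theorem~\ref{thm:riem} uses no complex structure, and it has the following general consequence.

\begin{corollary}
For a path of admissible metrics, with $\Lambda$ as in Theorem~\ref{thm:riem},
\[
\log\diam(g_1)\le\Lambda+C(1+\Lambda)^{2/3},
\]
where $C$ depends only on $g_0$.
\end{corollary}

\begin{proof}
The Li--Yau estimate \cite{LY} gives
\[
K_\tau(x,x')\gtrsim\mu(B(x,\sqrt\tau))^{-1}e^{-\operatorname{dist}(x,x')^2/(3\tau)} .
\]
Laplacian comparison gives $\int\operatorname{dist}(x,\cdot)^2K_\tau(x,\cdot)\,d\mu\le2q\tau$. With \eqref{eq:classical}, these imply $\cH(\tau)\ge\log(\diam/\sqrt\tau)-C$. We may assume that $R=\log\diam(g_1)\ge2$. Then $\cE_R(g_1)\ge R^2-CR$, and Theorem~\ref{thm:riem} applies.
\end{proof}

In the divergence-free gauge, a path of unit-volume Ricci-flat metrics preserves the volume form. So in any dimension, and in particular for holonomy $G_2$ or $\mathrm{Spin}(7)$, the diameter can become unbounded only at infinite $L^2$-distance. In dimension four this goes back to Anderson \cite{And}.

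Two questions remain open. We do not know whether the error in Theorem~\ref{thm:distance} is bounded. Also, since our lower bound uses the Ricci-flat metrics, it does not cover abstract variations of Hodge structure of Calabi--Yau type.

\end{document}
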